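\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[thm]{\sc Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\sc Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Signature, surface singularities and Durfee's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We prove that more than two thirds of the eigenvalues of the intersection form of an isolated surface singularity in $\C^3$ are negative. This establishes Durfee's conjecture $6p_g\le\mu$ from 1978. For every multiplicity, we also find the optimal linear bound for the signature in terms of the Betti number of the Milnor fiber. For complete intersection surfaces, we prove the inequality $4p_g<\mu$ conjectured by Kerner and N\'emethi.
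\end{abstract}

\maketitle

\section{Introduction}

\subsection{Milnor fibers and the Coxeter transformation}
Let $f\colon(\C^3,0)\to(\C,0)$ be a holomorphic germ with an isolated critical point, and let $X$ be the surface $f=0$. The \textit{multiplicity} $d\ge2$ of $X$ is the degree of the lowest homogeneous part of $f$. The singularity is \textit{ordinary} if this part defines a smooth curve in the projective plane. The intersection of $X$ with a small sphere is a fibered link in $S^5$. Its fiber, the \textit{Milnor fiber}, is a four-manifold with the homotopy type of a wedge of $\mu$ two-spheres~\cite{Mi}. The second homology has a basis of vanishing cycles of self-intersection $-2$, and the monodromy acts as the \textit{Coxeter transformation}, the product of the $\mu$ corresponding reflections. We write $\mu_+$, $\mu_0$ and $\mu_-$ for the numbers of positive, zero and negative eigenvalues of the intersection form, and $\sigma=\mu_+-\mu_-$ for the \textit{signature}. Durfee~\cite{Du} showed that $\mu_++\mu_0=2p_g$, where $p_g=\dim H^1(Y,\cO_Y)$ is the \textit{geometric genus} and $Y$ is any resolution of~$X$.

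The case $d=2$ belongs to classical knot theory. If $f=g(x,y)+z^2$, then the intersection form is, up to sign, the symmetrised Seifert form of the algebraic link $g=0$, whose fiber surface is a plumbing of positive Hopf bands. For such plumbings in general, the size of the signature depends on the way the bands are arranged. Liechti showed that its modulus is at least two thirds of the first Betti number if they form a tree, and that no linear bound exists for divide links~\cite{Li}. For positive braids, there is a linear bound by Feller~\cite{Fe}, improved to one quarter by Greene and Liechti~\cite{G-L}. For algebraic links, the optimal factor is one half, by a theorem of Tomari~\cite{To}. We solve the corresponding problem for surface singularities of every multiplicity.

\subsection{Durfee's conjecture}
The following conjecture predicts that at least two thirds of the eigenvalues of the intersection form are negative.

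\begin{conjecture}[{\cite{Du}}]
Every isolated surface singularity in $\C^3$ satisfies $6p_g\le\mu$.
\end{conjecture}

It was proven for $d=2$ by Tomari~\cite{To}, for $d=3$ by Ashikaga~\cite{As}, for weighted homogeneous singularities by Xu and Yau~\cite{X-Y}, for $f=g(x,y)+z^n$ by N\'emethi~\cite{Ne} and for absolutely isolated singularities by Melle-Hern\'andez~\cite{Me}. Koll\'ar and N\'emethi proved it when the intersection form of the resolution is unimodular, and showed that the signature is always negative~\cite{Ko-N}. The strongest general result we know of is Enokizono's inequality $6p_g\le\mu+1-\chi(A)$, where $A$ is the exceptional curve of the minimal resolution~\cite{En1}. It leaves the conjecture open when the Euler characteristic $\chi(A)$ is negative. We prove the conjecture in general, in the sharp form that Xu and Yau obtained in the weighted homogeneous case.

\begin{thm}
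\label{durfee}
Every isolated surface singularity in $\C^3$ of multiplicity $d$ satisfies
$$6p_g\le\mu-d+1,$$
with equality if and only if it is ordinary. In particular, $\mu_->\frac23\mu$.
\end{thm}

The Tjurina number $\tau=\dim\C\{x,y,z\}/(f,f_x,f_y,f_z)$ satisfies $\mu-\tau\le2p_g$ by a result of Wahl~\cite{Wa2}. As observed by Almir\'on, who conjectured the following bound~\cite{Al}, it is therefore a consequence of Theorem~\ref{durfee}.

\begin{cor}
Every isolated surface singularity in $\C^3$ satisfies $\mu/\tau<\frac32$.
\end{cor}

\subsection{Signature}
Enokizono's inequality implies $-\sigma>\mu/3$, while for $d=2$ one has the factor one half mentioned above. These are the two extreme cases of the following bound.

\begin{thm}
\label{signature}
Every isolated surface singularity in $\C^3$ of multiplicity $d$ satisfies
$$-\sigma>\frac{d+1}{3d}\,\mu.$$
\end{thm}

The factor is optimal for every $d$, see Remark~\ref{optimal}. Theorem~\ref{signature} also bounds the Levine--Tristram signatures $\sigma_\omega$ of a classical algebraic link $L$, defined by $g(x,y)=0$. Indeed, the singularity $g(x,y)+z^n$ has Milnor number $(n-1)b_1(L)$, where $b_1(L)$ is the first Betti number of the fiber surface. Up to sign, its signature is the sum of the $\sigma_\omega(L)$ over the $n$-th roots of unity~\cite{Ka}. Dividing by $n$ and letting $n$ tend to infinity, we obtain the following.

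\begin{cor}
If $L$ is the link of a plane curve singularity of multiplicity $m$, then the mean of $\sigma_\omega(L)$ over the unit circle has modulus at least $\frac{m+1}{3m}b_1(L)$.
\end{cor}

\subsection{Complete intersections}
The invariants $\mu$ and $p_g$ are defined in the same way for isolated complete intersection singularities. Kerner and N\'emethi found that $6p_g\le\mu$ fails in higher codimension, and that no factor larger than four can work in all codimensions~\cite{Ke-N}. For surfaces, they conjectured the following statement. Enokizono proved it under a condition on $\chi(A)$, and showed that the signature is negative~\cite{En2}.

\begin{thm}
\label{icis}
Every two-dimensional isolated complete intersection singularity that is not smooth satisfies $4p_g<\mu$.
\end{thm}

As in~\cite{Ko-N,En1}, the task is to bound the self-intersection of the canonical cycle of the minimal resolution. We compare it with $\mu$ by means of the polar curve. The resulting inequality is stated in Section~\ref{s:signature}, where we deduce Theorems~\ref{durfee} and~\ref{signature}. It is proven in Sections~\ref{s:cycles} and~\ref{s:polar}: we project $X$ to a plane and use that the intersection form is definite on the surface of pairs of points with the same image. A global relative of this step, the Hodge index theorem on a fiber product of two branched coverings, appears in Kulikov's work on Chisini's conjecture~\cite{Ku}. Section~\ref{s:icis} contains the proof of Theorem~\ref{icis}, and we close with two questions.

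\section{Signature of surface singularities}
\label{s:signature}

Let $X$ be a singular germ of a two-dimensional isolated complete intersection, of multiplicity $d$. Let $Y\to X$ be the minimal resolution and $A$ its exceptional curve. We write $s\ge1$ for the number of irreducible components of $A$ and $b$ for its first Betti number. The dualising sheaf of $X$ is generated by a two-form $\Omega$, whose divisor $K$ on $Y$ is supported on $A$. The formulas of Laufer~\cite{La} and Durfee~\cite{Du} state that
\begin{equation}
\label{laufer}
12p_g=\mu-K^2+b-s,\qquad \mu_++\mu_0=2p_g,\qquad \mu_0=b,
\end{equation}
see~\cite{Wa1,St} for complete intersections. Since $-\sigma=\mu+b-4p_g$, they yield
\begin{equation}
\label{sigma}
-3\sigma=2\mu+K^2+2b+s.
\end{equation}
Let $C$ be a generic hyperplane section of $X$ through the origin. It is a reduced curve of multiplicity $d$. We denote its Milnor number by $\mu'$ and its number of branches by~$r$.

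\begin{prop}
\label{main}
If $X\subset\C^3$, then $-dK^2\le(d-1)\mu-2\mu'+1$.
\end{prop}

\begin{lem}
\label{betti}
In any codimension, we have $b\le\mu'-r+1$.
\end{lem}

We first show how these two statements imply our results on surfaces in $\C^3$.

\begin{proof}[Proof of Theorem~\ref{signature}]
Proposition~\ref{main} can be written as
\begin{equation}
\label{main2}
\mu+K^2\ge\frac{\mu+2\mu'-1}{d}.
\end{equation}
Since $\mu'\ge1$, formula~\eqref{sigma} gives $-3\sigma>\mu+\mu/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{durfee}]
Write $\mu'=(d-1)^2+e$. The delta invariant of the plane curve $C$ is at least $d(d-1)/2$. Milnor's formula $\mu'=2\delta-r+1$ from~\cite{Mi} thus gives $e\ge d-r\ge0$. By Lemma~\ref{betti},
$$b\le(d-1)^2+e-(d-e)+1=d^2-3d+2+2e.$$
Next, write $\mu=(d-1)^3+2(d-1)e+\varepsilon$. Teissier's inequality $(d-1)\mu\ge(\mu')^2$, see~\cite{Te2}, says that $(d-1)\varepsilon\ge e^2$. In terms of $e$ and $\varepsilon$, inequality~\eqref{main2} reads
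$$\mu+K^2\ge d^2-d-1+2e+\varepsilon/d.$$
Using~\eqref{laufer}, we get
$$2(\mu-6p_g)=\mu+K^2-b+s\ge2d-3+s+\varepsilon/d\ge2(d-1).$$

If equality holds, then $\varepsilon=e=0$, so $\mu=(d-1)^3$. Now $\mu$ is the intersection number of the three partial derivatives of $f$, each of which has order at least $d-1$. It equals $(d-1)^3$ exactly when their parts of degree $d-1$ have no common zero in the projective plane, that is, when the singularity is ordinary. Conversely, an ordinary singularity is resolved by one blow-up, and $A$ is a smooth plane curve of degree $d$ with $A^2=-d$. Hence $s=1$, $b=(d-1)(d-2)$ and $K^2=-d(d-2)^2$, and~\eqref{laufer} gives $6p_g=d(d-1)(d-2)=\mu-d+1$.
\end{proof}

\begin{remark}
\label{optimal}
Consider $f=x^{dk}+y^{dk}+z^d$, for which $\mu=(d-1)(dk-1)^2$ and $\mu'=(d-1)(dk-1)$. The minimal resolution is obtained by blowing up the origin of the $(x,y)$-plane and normalising. The curve $A$ is a $d$-fold cyclic cover of the projective line, branched in $dk$ points, and $A^2=-d$. Thus $s=1$ and $b=(d-1)(dk-2)$, and the adjunction formula gives $-dK^2=(\mu'-1)^2$. As $(d-1)\mu=(\mu')^2$, Proposition~\ref{main} is an equality for all $d$ and $k$. By~\eqref{sigma}, the quotient $-\sigma/\mu$ tends to $(d+1)/(3d)$ as $k$ tends to infinity.
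\end{remark}

\section{Cycles and hyperplane sections}
\label{s:cycles}

We work over a small representative of $X$, which we shrink when necessary. The surfaces on which we compute are smooth, but not necessarily connected. Each of their components maps properly onto $X$, with finite fibers outside the origin. An \textit{exceptional curve} is an irreducible curve over the origin, and a \textit{cycle} is a linear combination of exceptional curves. By Mumford's theorem~\cite{Mu}, applied to the Stein factorisation,
$$\ip{D}{E}=-D\cdot E$$
is a positive definite form on cycles. We write $\|D\|^2=\ip DD$. If $a$ is a map of degree $n$ between two such surfaces over $X$, then $a^*$ and $a_*$ are adjoint and $a_*a^*=n$. In particular, $\ip{a^*D}{a^*E}=n\ip DE$.

A cycle $D$ is \textit{anti-nef} if $\ip DE\ge0$ for all exceptional curves $E$. This property is preserved by pull-back. If a holomorphic function has divisor $D+G$, where $D$ is a cycle and $G$ contains no exceptional curve, then
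\begin{equation}
\label{principal}
\ip DE=G\cdot E\quad\text{for every cycle }E.
\end{equation}
In particular, $D$ is anti-nef. We repeatedly use the following consequence of the Cauchy--Schwarz inequality:
\begin{equation}
\label{cs}
\ip DE\ge\|D\|^2\quad\text{implies}\quad\|E\|^2\ge\|D\|^2.
\end{equation}
The hypothesis holds, for example, if $D$ is anti-nef and $E\ge D$.

Let $Y'\to Y$ be a sequence of blow-ups such that the reduced exceptional divisor $A'$ of $Y'$ has simple normal crossings and the maximal ideal of $X$ generates an invertible sheaf $\cO(-Z)$. Then $Z\ge A'$ and $\|Z\|^2=d$. By Bertini's theorem, the generic linear function $y$ defining $C$ has divisor $Z+\widetilde C$, where $\widetilde C$ consists of $r$ disjoint discs, each meeting $A'$ transversely in one smooth point. Let $-\kappa'$ be the divisor of $\Omega$ on $Y'$, and let $\kappa$ be the pull-back of $-K$ to $Y'$. Since $Y$ is minimal, the adjunction formula shows that $-K$ and $\kappa$ are anti-nef. Finally, put
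$$\Lambda=\kappa'+Z-A'.$$

\begin{lem}
\label{lambda}
We have $\ip\Lambda Z=\mu'-1$ and $\ip\Lambda\kappa\ge\|\kappa\|^2=-K^2$.
\end{lem}

\begin{proof}
For an exceptional curve $E$, let $m_E$ be its coefficient in $Z$, and let $E^\circ$ be the complement in $E$ of $\widetilde C$ and of the other exceptional curves. By~\eqref{principal} and the adjunction formula,
$$\ip\Lambda E=(-\kappa'+A'+\widetilde C)\cdot E=-\chi(E^\circ).$$
A nearby fiber $F$ of $y$ on $X$ is a Milnor fiber of $C$, so $\chi(F)=1-\mu'$. On the other hand, A'Campo's formula~\cite{AC} states that $\chi(F)=\sum m_E\chi(E^\circ)$. This proves the first statement. For the second, note that $\Lambda\ge\kappa'$ and that $\kappa'$ pushes forward to $-K$ on $Y$. Thus $\ip\Lambda\kappa\ge\ip{\kappa'}{\kappa}=-K^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{betti}]
The surface $F$ is the page of an open book on the link $\partial Y'$ of $X$, with binding $\partial\widetilde C$, see~\cite{Ha}. Hence $H_1(F;\Q)$ surjects onto $H_1(\partial Y';\Q)$. Since the intersection form of $Y'$ is nondegenerate, the latter is isomorphic to $H_1(Y';\Q)\cong\Q^b$. The boundary circles of $F$ span a subspace of dimension $r-1$ in $H_1(F;\Q)\cong\Q^{\mu'}$, and they bound discs in $Y'$.
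\end{proof}

\section{The polar curve and the surface of pairs}
\label{s:polar}

In this section, $X\subset\C^3$. We choose generic linear coordinates $x,y,z$, with $y$ as in Section~\ref{s:cycles}. After multiplication by a unit, $f$ is a Weierstrass polynomial of degree $d$ in $z$, and we take $\Omega=dx\wedge dy/f_z$. The \textit{polar curve} $\Gamma$ is the divisor of $f_z$ on $X$. It is reduced by Bertini's theorem, as the partial derivatives of $f$ have no common zero outside the origin. No branch of $\Gamma$ lies in the plane $y=0$, since $f(x,0,z)$ is reduced. The formula of L\^e and Teissier~\cite{Le,Te1} states that
\begin{equation}
\label{teissier}
\dim\C\{x,y,z\}/(f,f_x,f_z)=\mu+\mu'.
\end{equation}
In other words, the orders of $f_x$ along the branches of $\Gamma$ add up to $\mu+\mu'$.

Let $n$ be a common multiple of the coefficients of $Z$ and of the orders of $y$ along the branches of $\Gamma$. We substitute $y=t^n$ and consider the surface
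$$X_n=\{f(x,t^n,z)=0\}.$$
It is singular at the origin, and nowhere else by~\eqref{teissier}. Let $S$ be its minimal resolution, and let $-\kappa_S$ be the divisor of $dx\wedge dt/f_z$ on $S$. As before, $\kappa_S$ is an anti-nef cycle. Write
$$\dv(f_z)=J+\Gamma_S$$
on $S$, where $J$ is a cycle and $\Gamma_S$ contains no exceptional curve. A branch of $\Gamma$ on which $y$ has order $l$ lifts to $l$ branches parametrised by $t$. Therefore, $\Gamma_S$ is a sum of distinct sections $\gamma_i$ of the function $t$, and~\eqref{teissier} becomes
\begin{equation}
\label{orders}
\sum_i\operatorname{ord}_t(f_x\circ\gamma_i)=n(\mu+\mu').
\end{equation}

We need two lemmas. The first compares $S$ with $Y$, and the second is the main estimate.

\begin{lem}
\label{semistable}
The divisor of $t$ on $S$ is reduced. We have $\|\kappa_S\|^2\ge-nK^2$, and there is an anti-nef cycle $H\le\dv(x)$ on $S$ with
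$$\|H\|^2=nd\qquad\text{and}\qquad\ip{\kappa_S}{H}=n(\mu'-1).$$
\end{lem}

\begin{lem}
\label{pairs}
We have $n(\mu+\mu')\ge\ip{\kappa_S}{J}+\frac{1}{d-1}\|J\|^2$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{main}]
The divisor of $dx\wedge dt$ on $S$ is $J+\Gamma_S-\kappa_S$. At a general point of an exceptional curve, Lemma~\ref{semistable} provides coordinates of the form $(t,u)$, in which $dx\wedge dt=x_u\,du\wedge dt$. Every power of $t$ dividing $x$ also divides $x_u$. Hence $J\ge\kappa_S+H$. Since $\kappa_S$ and $H$ are anti-nef, we get from~\eqref{cs} and the two lemmas that
\begin{align*}
(d-1)n(\mu+\mu')&\ge(d-1)\ip{\kappa_S}{\kappa_S+H}+\|\kappa_S+H\|^2\\
&=d\|\kappa_S\|^2+(d+1)\ip{\kappa_S}{H}+\|H\|^2\\
&\ge n\big(-dK^2+(d+1)(\mu'-1)+d\big).
\end{align*}
Dividing by $n$ gives $(d-1)\mu\ge-dK^2+2\mu'-1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{semistable}]
Let $S'$ be the minimal resolution of the normalisation of $\{(p,t)\in Y'\times\C: y(p)=t^n\}$, and let $g\colon S'\to Y'$ be the projection, which has degree $n$. The surface $S'$ is a resolution of $X_n$. This is the usual semistable reduction~\cite[III.10]{BHPV}, and we recall its local form.

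At a smooth point of $A'\cup\widetilde C$, there are coordinates $(u,v)$ with $y=u^m$. The normalisation consists of the $m$ smooth sheets $u=\zeta t^{n/m}$, where $\zeta^m=1$. At a double point, we have $y=u^lv^m$. The normalisation consists of $\gcd(l,m)$ copies of the surface $\alpha\beta=t^{n/\lcm(l,m)}$, on which $u$ and $v$ are constant multiples of powers of $\alpha$ and $\beta$. Resolving such a surface inserts a chain of rational curves, possibly empty, along each of which $t$ vanishes to first order. Thus $\dv(t)$ is reduced with simple normal crossings on $S'$. Furthermore, in the two cases the forms $du\wedge dv/u$ and $du\wedge dv/(uv)$, respectively, pull back to forms with divisor $-\dv(t)$. Every meromorphic two-form $\theta\neq0$ on $Y'$ therefore satisfies
$$\dv(g^*\theta)+\dv(t)=g^*\big(\dv(\theta)+A'+\widetilde C\big).$$
Taking $\theta=\Omega/y$, we find that the divisor of $dx\wedge dt/f_z$ on $S'$ is $-g^*\Lambda$.

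The map $\rho\colon S'\to S$ successively contracts smooth rational curves of self-intersection $-1$. Since $\dv(t)$ is reduced and principal, such a curve meets the rest of $\dv(t)$ in exactly one point. So $\dv(t)$ stays reduced with simple normal crossings at every step. Moreover,
\begin{equation}
\label{discrepancy}
\rho^*\kappa_S=g^*\Lambda+R,
\end{equation}
where $R\ge0$ is supported on the curves contracted by $\rho$.

We claim that $\rho$ contracts no curve $E$ with $\ip{g^*Z}{E}\ne0$. By~\eqref{principal}, such a curve maps onto an exceptional curve of $Y'$ that meets $\widetilde C$. At the intersection point, one of the exponents $l,m$ is equal to one, so there is a single point of the normalisation above it. Hence $E$ is joined to a disc in $\dv(t)$ by a chain as above. Each curve of the chain meets only its two neighbours, and the disc meets only its one neighbour. No curve of the chain can be contracted before $E$. If $E$ could be contracted at some step, then the connected divisor $\dv(t)$ would at this step consist only of $E$, the chain and the disc. All exceptional curves could then be contracted one after the other, and the normal surface $X_n$ would be smooth. This proves the claim.

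It follows that $g^*Z=\rho^*H$ for the cycle $H=\rho_*g^*Z$. This cycle is anti-nef, and $H\le\dv(x)$ because $x$ lies in the maximal ideal of $X$. We have $\|H\|^2=n\|Z\|^2=nd$. By~\eqref{discrepancy} and Lemma~\ref{lambda}, we also have $\ip{\kappa_S}{H}=n\ip\Lambda Z=n(\mu'-1)$. Finally, since $g^*\kappa$ is anti-nef,
$$\ip{\rho^*\kappa_S}{g^*\kappa}\ge n\ip\Lambda\kappa\ge n\|\kappa\|^2=\|g^*\kappa\|^2,$$
and~\eqref{cs} yields $\|\kappa_S\|^2\ge-nK^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pairs}]
The projection of $X_n$ to the $(x,t)$-plane is finite of degree $d$. Let $D\subset X_n\times X_n$ be the closure of the set of pairs of distinct points $(x,t,z)$ and $(x,t,z')$ with the same image. Both projections $D\to X_n$ are finite of degree $d-1$. Choose a resolution $V$ of the normalisation of $D$, modified only over the origin, on which they lift to holomorphic maps
$$a,a'\colon V\to S.$$
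We construct a cycle on $V$ whose squared norm is $n(\mu+\mu')-\ip{\kappa_S}{J}$, and then bound this norm from below.

\textit{Step 1: the function $z-z'$.} Outside the origin, $z-z'$ can only vanish at points $(q,q)\in D$ with $f_z(q)=0$. At such a point $q$, we have $f_x\ne0$ by~\eqref{teissier}, so $(t,z)$ are coordinates on $X_n$. In these coordinates, $\partial x/\partial z=-f_z/f_x$ vanishes to first order along one of the sections $\gamma_i$. Thus, on each level set of $t$, the function $x$ has a nondegenerate critical point on this section. Near $(q,q)$, the surface $D$ is the graph of the involution exchanging the two sheets of $x$. In particular it is smooth, and $z-z'$ vanishes to first order along the fixed curve. On $V$, we obtain
$$\dv(z-z')=W+G,$$
where $W$ is a cycle and $G$ is the sum of sections $G_i$ of $t$ with $a\circ G_i=a'\circ G_i=\gamma_i$.

\textit{Step 2: an exceptional curve $E\subset V$ along which $a=a'$ is contracted by~$a$.} Otherwise, let $q$ be a general point of the exceptional curve $a(E)$, with coordinates $(t,u)$ centred at $q$. Near $q$, the function $x_u$ is a unit times a power $t^m$. So $x=x(t,0)+t^m\xi$, where $(t,\xi)$ are again coordinates. It follows that the map $(x,t)$ is injective on the part $t\ne0$ of a neighbourhood of $q$. Now take a general point $v\in V$ close to a point of $E$ above $q$. Then $a(v)$ and $a'(v)$ are distinct points of this part with the same $x$ and $t$, a contradiction.

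\textit{Step 3: the correction cycle.} Being a section, each $\gamma_i$ meets the fiber $t=0$ at a point $p$ where $dt\neq0$. For the finitely many points $p$ arising in this way, choose disjoint neighbourhoods $U_p\subset S$ with coordinates $(t,u)$. On the open set $V_p=a^{-1}(U_p)\cap a'^{-1}(U_p)$, consider the function
$$\varphi=u\circ a-u\circ a'.$$
It vanishes exactly where $a=a'$. Along $G_i\cap V_p$, for $t\ne0$, the quotient $(z-z')/\varphi$ takes the value $z_u\circ\gamma_i$, which is nonzero since $(t,z)$ are coordinates there. So the non-exceptional part of $\dv(\varphi)$ is $G\cap V_p$. By Step~2, each exceptional curve in $\dv(\varphi)$ is mapped to a point of $U_p$ by both $a$ and $a'$, and hence lies entirely in $V_p$. Summing over $p$, we get a cycle $T$, supported in the disjoint union of the $V_p$, such that
$$\dv(\varphi)=T+G\ \text{ on each }V_p\qquad\text{and}\qquad a_*T=0.$$
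A compact curve in $V_p$ has intersection number zero with $\dv(\varphi)$. Together with~\eqref{principal}, this gives $\ip{W-T}{T}=(G+T)\cdot T=0$. Consequently,
$$\|W-T\|^2=\ip{W}{W-T}=G\cdot(W-T).$$

\textit{Step 4: the norm of $W-T$.} The point $G_i(0)$ lies in some $V_p$, where $W-T$ is the divisor of $(z-z')/\varphi$. Hence $G_i\cdot(W-T)=\operatorname{ord}_t(z_u\circ\gamma_i)$. On $U_p$, we have
$$\frac{dx\wedge dt}{f_z}=-\frac{dz\wedge dt}{f_x}=-\frac{z_u}{f_x}\,du\wedge dt,$$
so $\dv(z_u)=\dv(f_x)-\kappa_S$. Summing over $i$ and using~\eqref{orders} and~\eqref{principal}, we get
$$\|W-T\|^2=n(\mu+\mu')-\Gamma_S\cdot\kappa_S=n(\mu+\mu')-\ip{\kappa_S}{J}.$$
On the other hand, since $a_*T=0$ and $a\circ G_i=\gamma_i$,
$$\ip{W-T}{a^*J}=G\cdot a^*J=\Gamma_S\cdot J=\|J\|^2,$$
while $\|a^*J\|^2=(d-1)\|J\|^2$. The Cauchy--Schwarz inequality now gives $\|W-T\|^2\ge\|J\|^2/(d-1)$, which proves the lemma.
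\end{proof}

\section{Complete intersections}
\label{s:icis}

Let $X\subset\C^{c+2}$ be defined by $f_1=\dots=f_c=0$, where $c\ge1$. We take the embedding to be minimal, so that every $f_i$ has order at least two. Choose coordinates $y,z_0,\dots,z_c$, with $y$ as in Section~\ref{s:cycles}. Let $I\subset\cO_X$ be the ideal generated by the maximal minors $\Delta_0,\dots,\Delta_c$ of the matrix $(\partial f_i/\partial z_l)$, where $\Delta_l$ omits the variable $z_l$. We can choose $\Omega$ such that $dz_l\wedge dy=\pm\Delta_l\,\Omega$ for all $l$. By the formula of L\^e and Greuel~\cite{Le,Gr}, we have $\dim\cO_X/I=\mu+\mu'$.

In this section, $J$ denotes the exceptional part of the divisor of a general element of $I$ on $Y'$. It is an anti-nef cycle. The following lemma takes the place of Lemma~\ref{pairs}. It is a counterpart in characteristic zero of a bound of Hanes on Hilbert--Kunz multiplicities~\cite{Hn}.

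\begin{lem}
\label{colength}
We have $2(\mu+\mu')\ge\big(1+\frac1c\big)\|J\|^2$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{icis}]
Let $E$ be an exceptional curve with coefficient $m$ in $Z$. The functions $y$ and $z_l$ vanish to order at least $m$ along $E$, so $dz_l\wedge dy$ vanishes to order at least $2m-1$. Hence $J\ge\kappa'+2Z-A'=\Lambda+Z$. Pairing with $Z$ and with $\kappa$, we get from Lemma~\ref{lambda} and~\eqref{cs} that
$$\ip JZ\ge\mu'+d-1\qquad\text{and}\qquad\|J-Z\|^2\ge-K^2.$$
Furthermore, $I$ lies in the $c$-th power of the maximal ideal. So $J\ge cZ$, and $\|J\|^2\ge c\ip JZ$. By Lemma~\ref{colength},
\begin{align*}
2(\mu+\mu')\ge\|J\|^2+\ip JZ&=\|J-Z\|^2+3\ip JZ-d\\
&\ge-K^2+3\mu'+2d-3.
\end{align*}
Lemma~\ref{betti} gives $b\le\mu'$, so~\eqref{laufer} yields
$$3\mu-12p_g=2\mu+K^2-b+s\ge2d-3+s>0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{colength}]
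Blow up $Y'$ until $I$ generates an invertible sheaf $\cO(-B)$ on the resulting surface $Y''$. Let $K''$ be the divisor of $\Omega$ on $Y''$. The cycle $B$ pushes forward to $J$, so $\|B\|\ge\|J\|$.

Since $\cO_X$ is Cohen--Macaulay of dimension two and $I$ has finite colength, the Hilbert--Burch complex
$$0\to\cO_X^c\to\cO_X^{c+1}\to\cO_X\to0$$
is a resolution of $\cO_X/I$. Pull it back to $Y''$. The kernel $\cE$ of the surjection $\cO^{c+1}\to\cO(-B)$ is a vector bundle of rank $c$ containing $\cO^c$, and the determinant of this inclusion has divisor $B$. The cohomology sheaves of the pulled back complex are $\cO_B$ and $\cE/\cO^c$.

We compute the Euler characteristic of its hypercohomology in two ways. We have $H^0(Y'',\cO)=\cO_X$. The finite-dimensional space $H^1(Y'',\cO)$ contributes nothing, because the alternating sum of the ranks in the complex is zero. Therefore,
$$\mu+\mu'=\dim\cO_X/I=\chi(\cO_B)-\chi(\cE/\cO^c).$$

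Let $\cE_i$ be the saturation in $\cE$ of the first $i$ summands of $\cO^c$. The quotient $\cE_i/\cE_{i-1}$ is torsion-free of rank one. It contains $\cO$ and agrees with it away from the exceptional curves. Hence it is a subsheaf of finite colength in $\cO(B_i)$ for some cycle $B_i\ge0$. Taking determinants gives $B_1+\dots+B_c=B$. By the Riemann--Roch theorem, $2\chi(\cO_B)=\|B\|^2-K''\cdot B$ and
$$2\chi(\cE/\cO^c)\le\sum_i2\chi\big(\cO(B_i)/\cO\big)=-\sum_i\|B_i\|^2-K''\cdot B.$$
Altogether, $2(\mu+\mu')\ge\|B\|^2+\sum_i\|B_i\|^2\ge\big(1+\frac1c\big)\|B\|^2$.
\end{proof}

\section{Higher dimensions and Coxeter diagrams}

For an isolated hypersurface singularity of dimension $n\ge3$, the expected inequality is $(n+1)!\,p_g\le\mu$, see~\cite{Sa,Ke-N}. We do not prove this. Our argument uses the dimension twice: in formula~\eqref{laufer}, and in the definiteness of the intersection form on cycles.

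\begin{question}
Can the spaces of tuples of points in a fiber of a generic projection be used to bound $p_g$ by $\mu/(n+1)!$ in higher dimensions?
\end{question}

Theorem~\ref{durfee} says that the symmetric form given by the Coxeter--Dynkin diagram of a singularity is definite on a subspace of more than two thirds of the dimension. For trees, this follows from the signature bound of~\cite{Li}. For the diagrams of divides it is false, since the divide knots of signature two constructed there have arbitrarily large genus. It thus cannot be deduced from the existence of a basis of vanishing cycles alone.

\begin{question}
Is there a combinatorial property of Coxeter--Dynkin diagrams, shared by all surface singularities in $\C^3$, that implies $\mu_->\frac23\mu$?
\end{question}

\end{document}
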